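\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Sat}{Sat}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\ONE}{\mathbf{1}}
\newcommand{\hW}{\widehat W}
\newcommand{\eps}{\varepsilon}

\title{Faster Subexponential Algorithm for Unique Games via Buffers}
\author{Claude}
\date{Autonomous unpublished manuscript}

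\begin{document}
\maketitle

\begin{abstract}
We improve the exponent in the subexponential algorithm for Unique Games. Consider a game with $n$ vertices, $m$ constraints, and alphabet size $k$, in which a $1-\eps$ fraction of the constraints can be satisfied. We show how to satisfy half of the constraints in time
$$(nk)^{O_\eps(n^{\beta})}\poly(m),\qquad\text{where}\qquad \beta=O\big(\eps\log(1/\eps)\big).$$
The best previous exponent that we know of, which comes from the method of Arora, Barak, and Steurer (2010), is $\beta=O(\eps^{1/3})$. The new exponent matches their exponent $O(\eps)$ for Small Set Expansion up to the logarithmic factor.

We derive this bound from a result on Unique Games with buffers. For all $\beta,\eta\in(0,1]$, in time $(nk)^{O(n^\beta/\beta^2)}\poly(m)$, we label all but an $\eta$ fraction of the vertices so that the number of violated constraints is within a factor of $O\big(\frac{\log(2/\beta)}{\beta\eta}\big)$ of the optimum. We also obtain faster algorithms for games of small value and for $d$-to-$1$ games. The proofs build on the idea of Makarychev, Makarychev, Shan, and Vijayaraghavan (2023) that a buffer removes the square root from Cheeger's inequality.
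\end{abstract}

\section{Introduction}
Unique Games is a constraint satisfaction problem that plays a central role in the theory of approximation algorithms. An instance consists of a multigraph $G=(V,E)$ with $n$ vertices, $m$ edges, and no loops, an alphabet $[k]$ with $k\ge 2$, and a permutation $\pi_e$ of $[k]$ for every edge $e=(u,v)$. We also call the edges \emph{constraints}. A labeling $\sigma:V\to[k]$ satisfies $e$ if $\sigma(v)=\pi_e(\sigma(u))$. The \emph{value} of the game is the largest fraction of constraints satisfied by a labeling. Khot~\cite{Kho02} conjectured that for all $\eps,\delta>0$ and large enough $k$, it is NP-hard to tell games of value at least $1-\eps$ from games of value at most $\delta$.

Arora, Barak, and Steurer~\cite{ABS15} discovered that this problem can be solved in subexponential time. In the sharpest form that we know of (see \cite{Ste10a,BRS11}), their method takes a game of value $1-\eps$ and satisfies half of the constraints in time roughly
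\begin{equation}\label{eq:abs}
\exp\big(k\, n^{O(\eps^{1/3})}\big).
\end{equation}
For the closely related Small Set Expansion problem, the same method has the much better running time
\begin{equation}\label{eq:sse}
\exp\big(n^{O(\eps)}\big).
\end{equation}
This leaves the question of whether the exponent for Unique Games can also be made linear in $\eps$. An NP-hardness proof does not answer this question. On the contrary, under the Exponential Time Hypothesis, every improvement of the exponent puts a stronger limit on how efficient a hardness reduction can be.

The gap between \eqref{eq:abs} and \eqref{eq:sse} has a simple source. An algorithm for Small Set Expansion can stop when it has found one small set with a small boundary. An algorithm for Unique Games has to continue inside this set, and it pays the square root in Cheeger's inequality at every level of the recursion.

In this work, we close the gap up to a factor of $\log(1/\eps)$ in the exponent. Our starting point is the Cheeger inequality with buffers of Makarychev, Makarychev, Shan, and Vijayaraghavan~\cite{MMSV23}. They cut an eigenvector at two thresholds, set aside the vertices between the thresholds as a buffer, and show that the cost of the resulting cut is linear in the eigenvalue. Following this idea, we keep every boundary in the recursion gradual, so that all losses are linear and simply add up. We make sharp cuts only after the recursion is over.

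\subsection{Unique Games with Buffers}
Let $w$ be a probability distribution on $V$, which we think of as vertex weights. An \emph{$\eta$-buffered labeling} consists of a buffer $B\subseteq V$ with $w(B)\le\eta$ and a labeling of $V\setminus B$. Its cost is the number of violated constraints with both endpoints in $V\setminus B$. Let $\OPT$ be the smallest number of constraints violated by a labeling of the entire set $V$. Our main result is as follows. Throughout the paper,
$$L(\beta)=\frac{\ln(2/\beta)}{\beta}.$$

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that given a unique game, vertex weights $w$, and parameters $\beta,\eta\in(0,1]$, finds an $\eta$-buffered labeling of cost at most
$$O\Big(\frac{L(\beta)}{\eta}\Big)\cdot\OPT$$
in time $(nk)^{O(n^\beta/\beta^2)}\poly(m)$.
\end{theorem}

\paragraph{Approximation results.}
For fixed $\beta$ and $\eta$, Theorem~\ref{thm:main} gives a constant factor pseudo-approximation for minimizing the number of violated constraints. The factor does not depend on $n$, $k$, or the value of the game, and the weights $w$ need not be related to the degrees. For comparison, the polynomial-time algorithms of \cite{GT06} and \cite{CMM06b}, which use no buffers, have approximation factors $O(\log n)$ and $O(\sqrt{\log n\log k})$.

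\subsection{Our result gives a faster algorithm for standard Unique Games}
Suppose that the game has value at least $1-\eps$. Let $w_u$ be the degree of $u$ divided by $2m$. Apply Theorem~\ref{thm:main} and label the buffer arbitrarily. At most $2\eta m$ constraints touch the buffer. Hence, the fraction of violated constraints is at most $2\eta+O(\eps L(\beta)/\eta)$. Taking $\eta=\min\{1,\sqrt{\eps L(\beta)}\}$, we get the following theorem.

\begin{theorem}\label{thm:ug}
For every $\beta\in(0,1]$, given a unique game of value at least $1-\eps$, we can find a labeling of value
$$1-O\Big(\sqrt{\frac{\eps\log(2/\beta)}{\beta}}\Big)$$
in time $(nk)^{O(n^\beta/\beta^2)}\poly(m)$. In particular, we can find a labeling of value $1/2$ with $\beta=O(\eps\log(2/\eps))$.
\end{theorem}

For the last statement, take $\beta=C\eps\ln(2/\eps)$ with a large constant $C$, so that $\eps L(\beta)\le 1/C$. (If this $\beta$ exceeds $1$, use exhaustive search.) Note that the alphabet size enters the exponent only through $\log k$. We do not know whether the factor $\log(2/\eps)$ can be removed.

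\paragraph{Applications.}
Consider a polynomial-time reduction from 3SAT to the problem of distinguishing games of value at least $1-\eps$ from games of value less than $1/2$. Suppose that it maps formulas of size $M$ to games with at most $M^{a}$ vertices. Under the Exponential Time Hypothesis, Theorem~\ref{thm:ug} implies that $a=\Omega\big(\frac{1}{\eps\log(2/\eps)}\big)$. Bound \eqref{eq:abs} gives only $a=\Omega(\eps^{-1/3})$.

\subsection{Games of small value and \texorpdfstring{$d$}{d}-to-1 games}
Our method also applies when the value of the game is small, or when we are willing to satisfy only a small fraction of the constraints.

\begin{theorem}\label{thm:small}
For all $\gamma\in(0,1)$ and $\beta\in(0,1]$, given a unique game of value at least $\gamma$, we can find a labeling of value at least $\frac18\gamma^{O(L(\beta))}$ in time $(nk)^{O_{\gamma,\beta}(n^\beta)}\poly(m)$.
\end{theorem}

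If $\delta\le1/64$, then $\sqrt\delta/8\ge\delta$. Thus, to get value $\delta$, it suffices to have $L(\beta)\ln(1/\gamma)\le c\ln(1/\delta)$ for a small constant $c>0$. We solve for $\beta$ as above.

\begin{corollary}\label{cor:gap}
Let $0<\delta<\gamma<1$, $\delta\le 1/64$, and $\nu=\ln(1/\gamma)/\ln(1/\delta)$. Given a unique game of value at least $\gamma$, we can find a labeling of value at least $\delta$ in time $(nk)^{O_{\gamma,\delta}(n^\beta)}\poly(m)$, where $\beta=O(\nu\log(2/\nu))$.
\end{corollary}

In a $d$-to-$d$ game, the pairs of labels allowed by each constraint form a $d$-regular bipartite graph. A $d$-to-$1$ game becomes a $d$-to-$d$ game once we make $d$ copies of every label on the side with the smaller alphabet. Split every constraint into $d$ perfect matchings. We get a unique game, in which the value of every labeling is exactly $d$ times smaller than in the original game. Now Theorem~\ref{thm:small} gives the following.

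\begin{corollary}\label{cor:dto1}
Let $d\ge2$ and $\beta\in(0,1]$. Given a $d$-to-$1$ or $d$-to-$d$ game of value at least $1/2$, we can find a labeling of value $d^{-O(L(\beta))}$ in time $(nk)^{O_{d,\beta}(n^\beta)}\poly(m)$.
\end{corollary}

For fixed $d$, we thus reach value $\delta$ with exponent $\beta=O\big(\frac{\log\log(1/\delta)}{\log(1/\delta)}\big)$. The algorithm of Steurer~\cite{Ste10b} for satisfiable $d$-to-$1$ games has exponent $O\big(1/\sqrt{\log(1/\delta)}\big)$. For $d=2$, the task in Corollary~\ref{cor:dto1} is NP-hard for every fixed $\beta$, by the 2-to-2 Games Theorem~\cite{KMS18}.

\subsection{Overview and Organization}
We first recall, informally, where the exponent $\eps^{1/3}$ comes from. If the random walk on $G$ has at most $n^\beta$ eigenvalues above $1-O(\eps)$, then the game can be solved by searching the top eigenspace of the label-extended graph~\cite{Kol11,ABS15}. Otherwise, $G$ has a set of relative size $n^{-\Omega(\beta)}$ and expansion $O(\sqrt{\eps/\beta})$. A recursion on such sets has depth about $1/\beta$. It cuts about a $\sqrt{\eps/\beta^3}$ fraction of the edges, and so it needs $\beta\gtrsim\eps^{1/3}$.

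Our algorithm looks for a \emph{soft labeling}: a labeling together with a nonnegative function on the vertices, which may fade out gradually. In Section~\ref{sec:warm-up}, we show that the two-threshold rounding of \cite{MMSV23} turns a soft labeling into a labeled set with a buffer, with only a linear loss. This tells us what the recursion has to preserve. We do not need a set $S$ with a small boundary. It is enough that the walk restricted to $S$ has a large top eigenvalue $\lambda(S)$.

In Section~\ref{sec:cells}, we introduce our main tool, \emph{spectral cells}. Roughly speaking, a cell is a set $S$ that locally maximizes $\lambda(S)/w(S)^{\alpha}$, where $\alpha=\xi/\ln n$ and $\xi$ is a parameter. Then $\lambda(S)\ge1-O(\xi)$, however many times we have shrunk the set. Local optimality forces the logarithm of the trace of the walk on $S$ to decrease by a factor of $1-\Omega(\alpha)$ in each step. So the trace drops to about $n^{\beta/2}$ after $t=O(\log(2/\beta)/\alpha)$ steps. Consequently, the number of eigenvalues within a factor of $1-O(\eps)$ of the top one is at most about
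$$n^{\beta/2}\exp(O(\eps t))=n^{\beta/2+O(\eps\log(2/\beta)/\xi)}.$$
This is $n^\beta$ for $\xi=\Theta(\eps L(\beta))$. The optimal labeling may behave badly on one particular cell. We therefore construct a short list of cells such that every good labeling is good on one of them.

In Section~\ref{sec:soft}, we find a soft labeling on such a cell by guessing the labels of about $n^\beta$ vertices. Here too we avoid a sharp decision: a vertex fades out as its two best labels approach a tie. In Section~\ref{sec:complete}, we remove labeled sets one by one and prove Theorems~\ref{thm:main} and~\ref{thm:small}. We prove the theorems about cells in Section~\ref{sec:cells-proofs}.

Several ingredients are known. The use of traces of random walks to find small sets is from \cite{ABS15}. The truncation in Lemma~\ref{lem:shrink} is the standard step from eigenvalues of small sets to decay of the walk; see Goel, Montenegro, and Tetali~\cite{GMT06}. The choice of $S$ resembles the choice of an $\alpha$-maximal subgraph in extremal graph theory~\cite{Tom24}. Soft labelings are a form of the fractional assignments used to analyze parallel repetition~\cite{BHH08,DS14}. We also use Maurey's sampling argument~\cite{Pis81}, projected gradient steps~\cite{Zin03}, and Trevisan's peeling scheme~\cite{Tre12}.

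As usual for spectral algorithms, we count operations on real numbers and assume that eigenvectors are computed exactly. We make no attempt to optimize the constants.

\paragraph{Other related work.}
In polynomial time, one can find a labeling of value $1-O(\sqrt{\eps\log k})$~\cite{CMM06a}. Better algorithms are known for games on expanders~\cite{AKK08} and for affine games on certified small-set expanders~\cite{BBK21}. Hopkins, Schramm, and Trevisan~\cite{HST20} gave subexponential linear programs for Unique Games. Ghoshal and Louis~\cite{GL21} studied the variant in which one deletes vertices in order to satisfy all the remaining constraints. Li~\cite{Li26} recently proved a sharp higher-order Cheeger inequality. Its loss grows with the number of eigenvalues, which is $n^\beta$ in our setting, and we do not use it.

\section{Warm up: Rounding a Soft Labeling with a Buffer}\label{sec:warm-up}
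From now on, we work with games that have vertex weights $w_u>0$ and edge costs $c_e\ge0$. We allow loops, but every loop must carry the identity permutation. In sums over the edges $e\ni u$, a loop at $u$ is counted twice. For costs $b=(b_e)$, let $\deg_b(u)=\frac12\sum_{e\ni u}b_e$.

\begin{definition}
Let $N\ge2$. A game is \emph{$N$-normalized} if $w(V)=1$ and $w_u\ge\max\{\deg_c(u),1/N\}$ for all $u$. Its value is $\max_\sigma c(\Sat(\sigma))$, where $\Sat(\sigma)$ is the set of edges satisfied by $\sigma$.
\end{definition}

In such a game, $c(E)\le1$ and $|V|\le N$. For functions on $V$, we let $\langle f,g\rangle=\sum_u w_uf(u)g(u)$, $\|f\|^2=\langle f,f\rangle$, and $\|f\|_1=\sum_uw_u|f(u)|$. A \emph{soft labeling} is a pair $(f,\sigma)$, where $\sigma$ is a labeling and $f$ is a nonnegative function that is not identically zero. Its value is
$$Q(f,\sigma)=\frac{1}{\|f\|^2}\sum_{e=(u,v)\in\Sat(\sigma)}c_ef(u)f(v).$$
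Since $\deg_c(u)\le w_u$, we have
\begin{equation}\label{eq:degrees}
\sum_{e=(u,v)\in E}c_e\big(f(u)^2+f(v)^2\big)\le2\|f\|^2.
\end{equation}

Let $P$ and $B$ be disjoint sets. We say that an edge is \emph{bad} for $(P,B,\sigma)$ if it joins $P$ to $V\setminus(P\cup B)$, or if it lies inside $P$ and is violated by $\sigma$. The next lemma is the rounding of \cite[Section 2]{MMSV23} with labels added.

\begin{lemma}\label{lem:buffer}
Let $\xi>0$ and $\eta\in(0,1]$. Given a soft labeling $(f,\sigma)$ of a normalized game with $Q(f,\sigma)\ge1-\xi$, we can find in polynomial time disjoint sets $P\neq\varnothing$ and $B$ such that $w(B)\le2\eta\, w(P)$ and the bad edges have total cost at most $\frac{8\xi}{\eta}w(P)$.
\end{lemma}
\begin{proof}
From \eqref{eq:degrees} and the bound on $Q(f,\sigma)$, we get
\begin{equation}\label{eq:soft-energy}
\sum_{e\in\Sat(\sigma)}c_e\big(f(u)-f(v)\big)^2+\sum_{e\notin\Sat(\sigma)}c_e\big(f(u)^2+f(v)^2\big)\le2\xi\|f\|^2.
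\end{equation}
Scale $f$ so that $\max f=1$. Choose $\tau$ uniformly in $(0,1)$ and let
$$P=\{u:f(u)^2>\tau\},\qquad B=\{u:\tau/(1+\eta)<f(u)^2\le\tau\}.$$
Then $P\ne\varnothing$, $\E[w(P)]=\|f\|^2$, and $\E[w(B)]\le\eta\|f\|^2$.

Consider an edge, and let $x\ge y$ be the values of $f$ at its endpoints. If the edge is violated, then it is bad with probability at most $x^2$. If it is satisfied, then it is bad only when $(1+\eta)y^2\le\tau<x^2$. This has probability at most $(1+1/\eta)(x-y)^2$, because
$$(1+1/\eta)(x-y)^2-\big(x^2-(1+\eta)y^2\big)=\frac{(x-(1+\eta)y)^2}{\eta}\ge0.$$
By \eqref{eq:soft-energy}, the cost $Y$ of the bad edges satisfies $\E[Y]\le\frac{4\xi}{\eta}\|f\|^2$. Thus, for some $\tau$,
$$\frac{w(B)}{\eta}+\frac{\eta\,Y}{4\xi}\le2w(P).$$
This gives both bounds. There are only $O(|V|)$ different pairs $(P,B)$, and we can try them all.
\end{proof}

When the value of the soft labeling is small, we use a single threshold (cf.~\cite{Ste10b,DS14}).

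\begin{lemma}\label{lem:small-round}
Given a soft labeling $(f,\sigma)$ of a normalized game with $Q(f,\sigma)\ge s>0$, we can find in polynomial time a set $P\neq\varnothing$ such that the satisfied edges inside $P$ cost at least $s^2/4$ times as much as all the edges that touch $P$.
\end{lemma}
\begin{proof}
Choose $P$ as in the previous proof. The expected cost of the satisfied edges inside $P$ is $J=\sum_{e\in\Sat(\sigma)}c_e\min\{f(u),f(v)\}^2$. By the Cauchy--Schwarz inequality and \eqref{eq:degrees},
$$s^2\|f\|^4\le J\cdot\sum_{e\in\Sat(\sigma)}c_e\max\{f(u),f(v)\}^2\le2J\|f\|^2.$$
So for some $\tau$, these edges cost at least $\frac{s^2}{2}w(P)$. The edges that touch $P$ cost at most $2w(P)$.
\end{proof}

\section{Spectral Cells}\label{sec:cells}
In this section, we define spectral cells and state two theorems about them. The proofs are in Section~\ref{sec:cells-proofs}. Fix an $N$-normalized game. The permutations play no role here.

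For costs $0\le b\le c$, define the operator $A_b$ by
$$(A_bf)(u)=\frac{1}{2w_u}\sum_{e\ni u}b_ef(v),$$
where $v$ is the other endpoint of $e$. It is self-adjoint, and $\langle f,A_bf\rangle=\sum_{e=(u,v)}b_ef(u)f(v)$. Its entries are nonnegative. By the Perron--Frobenius theorem, its norm is its largest eigenvalue, and this eigenvalue has a nonnegative eigenvector. We have
\begin{equation}\label{eq:energy}
\|f\|^2-\langle f,A_bf\rangle=\frac12\sum_{e=(u,v)}b_e\big(f(u)-f(v)\big)^2+\sum_u\big(w_u-\deg_b(u)\big)f(u)^2.
\end{equation}
All terms on the right are nonnegative, and so $\|A_b\|\le1$.

\begin{definition}
A \emph{cell} of strength $\lambda>0$ is a triple $(S,b,\psi)$ such that
\begin{enumerate}
\item $S\subseteq V$, $0\le b\le c$, and $b_e=0$ unless both endpoints of $e$ are in $S$;
\item $\psi$ is positive on $S$ and zero outside of $S$, and $\|\psi\|=1$;
\item $\|A_b\|=\lambda$ and $A_b\psi=\lambda\psi$.
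\end{enumerate}
The \emph{walk} of the cell is the operator $W=A_b/\lambda$, acting on functions on $S$. The \emph{edge distribution} of the cell is $\mu_e=b_e\psi(u)\psi(v)/\lambda$ for $e=(u,v)$.
\end{definition}

Note that $\sum_e\mu_e=\langle\psi,W\psi\rangle=1$. A cell of strength close to $1$ may have a large edge boundary, as long as $\psi$ is small near this boundary. The region where $\psi$ fades out serves as a buffer.

For $s\in(0,1)$ and $\beta\in(0,1]$, let
\begin{equation}\label{eq:tZ}
t=\Big\lceil\frac{4\ln(2/\beta)\ln N}{\ln(1/s)}\Big\rceil\qquad\text{and}\qquad Z^*=\Big(\frac{384}{\beta s^3}\Big)^2N^{\beta/2}.
\end{equation}
An \emph{$(s,\beta)$-cell} is a cell of strength at least $s^2$ whose walk satisfies $\tr W^{2t}\le Z^*$. Such a walk has at most $\theta^{-2t}Z^*$ eigenvalues of absolute value at least $\theta$, for every $\theta>0$.

\begin{theorem}\label{thm:one-cell}
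Given costs $0\le c'\le c$ with $\|A_{c'}\|\ge s$, we can find an $(s,\beta)$-cell $(S,b,\psi)$ with $b\le c'$ in time $\poly(|V|,|E|,t)$.
\end{theorem}

The next theorem gives a list of cells that works for every large set of edges at once. We will apply it to the unknown set of edges satisfied by the optimal labeling.

\begin{theorem}\label{thm:list}
Let $\gamma\in(0,1)$, $K\ge1$, and $s=\gamma^K$. Assume that $c(E)\ge\gamma$. In time polynomial in $|V|$, $|E|$, $t$, $1/\gamma$, and $1/(1-\gamma)$, we can find a list of $(s,\beta)$-cells with the following property. For every $E^*\subseteq E$ with $c(E^*)\ge\gamma$, some cell in the list has $\mu(E^*)\ge\gamma^3$.
\end{theorem}

It is important that the exponent $3$ does not depend on $K$. We pay for a small trace with the strength of the cell, but the game inside the cell remains almost as satisfiable as the original one.

\section{Finding a Soft Labeling}\label{sec:soft}
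In this section, we give an algorithm that finds a soft labeling of large value. Let
$$C_0=10^5\qquad\text{and}\qquad K=8C_0\,L(\beta).$$
Note that $K\ge C_0$ for all $\beta\in(0,1]$. The algorithm is shown in Figure~\ref{fig:alg}.

\begin{figure}[ht]
\begin{tcolorbox}
Let $s=\gamma^K$. Define $t$ and $Z^*$ by \eqref{eq:tZ}, and let $q=\lceil64\,\gamma^{-C_0(t+1)}Z^*\rceil$.
\begin{enumerate}
\item Compute the list of cells from Theorem~\ref{thm:list}.
\item For every cell and every sequence of $q$ labeled vertices of the cell, compute the vector $X$ defined in \eqref{eq:X}.
\item Convert every $X$ into candidate soft labelings as described in Step 3 below. Return the candidate of the largest value.
\end{enumerate}
\end{tcolorbox}
\caption{The algorithm for finding a soft labeling.}\label{fig:alg}
\end{figure}

\begin{theorem}\label{thm:soft}
Let $\gamma\in(0,1)$ and $\beta\in(0,1]$. Given an $N$-normalized game of value at least $\gamma$ on at most $n$ vertices, the algorithm finds a soft labeling of value at least $\gamma^{3K}$. It runs in time $(nk)^{O(q)}\poly\big(|E|,\frac1{1-\gamma}\big)$, and $q=O(\beta^{-2}\gamma^{-8K}N^\beta)$.
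\end{theorem}

\begin{proof}
We start with the running time. Since $\ln(1/s)=K\ln(1/\gamma)$,
$$\gamma^{-C_0(t+1)}\le\gamma^{-2C_0}N^{4C_0\ln(2/\beta)/K}\le\gamma^{-2K}N^{\beta/2}.$$
Together with \eqref{eq:tZ}, this gives the bound on $q$. Both $1/\gamma$ and $\ln N$ are at most $q$, and $t\le1+\ln N/(1-\gamma)$. Each cell yields at most $(nk)^q$ vectors $X$, and Step 3 takes polynomial time per vector. The bound on the running time follows. We now analyze the three steps.

\medskip\noindent\textbf{Step 1: A Good Cell.}
Let $\sigma$ be an optimal labeling. By Theorem~\ref{thm:list}, the list contains a cell $(S,b,\psi)$ of strength $\lambda\ge\gamma^{2K}$ with $\mu(\Sat(\sigma))\ge\gamma^3$. We consider only this cell.

We lift its walk to functions $F:S\times[k]\to\bbR$. We write $F(u)\in\bbR^k$ for the vector $(F(u,i))_i$ and $|F(u)|$ for its Euclidean length, and we use the norm $\|F\|^2=\sum_uw_u|F(u)|^2$. Let
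$$(\hW F)(u,i)=\frac{1}{2\lambda w_u}\sum_{e\ni u}b_eF(v,j),$$
where $v$ is the other endpoint of $e$, and $j$ is the label of $v$ that $e$ matches with the label $i$ of $u$. The operator $\hW$ is self-adjoint, has nonnegative entries, and satisfies
\begin{equation}\label{eq:lift}
\langle F,\hW F\rangle=\frac1\lambda\sum_{e=(u,v)}b_e\sum_{i=1}^kF(u,i)F(v,\pi_e(i)).
\end{equation}
The inner sum is at most $|F(u)|\,|F(v)|$ in absolute value. Hence, $\|\hW\|\le\|W\|=1$.

Let $\calC$ be the set of nonnegative functions $H$ such that each $H(u)$ has at most one nonzero coordinate. A nonzero $H\in\calC$ defines a soft labeling: let $f(u)=|H(u)|$ on $S$ and $f=0$ elsewhere, and label $u$ by the position of the nonzero coordinate of $H(u)$ (arbitrarily if $f(u)=0$). By \eqref{eq:lift} and since $b\le c$, the value of this soft labeling is at least $\lambda\langle H,\hW H\rangle/\|H\|^2$. So it suffices to find a nonzero $H\in\calC$ with
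\begin{equation}\label{eq:goal}
\langle H,\hW H\rangle\ge\gamma^{C_0}\|H\|^2.
\end{equation}
Define $F^*\in\calC$ by $F^*(u,\sigma(u))=\psi(u)$. Then $\|F^*\|=1$ and
\begin{equation}\label{eq:Fstar}
\langle F^*,\hW F^*\rangle=\mu(\Sat(\sigma))\ge\gamma^3.
\end{equation}

\medskip\noindent\textbf{Step 2: Guessing Labels.}
Write $\gamma=1-\eps$. We define a number $\theta$ and an orthogonal projection $\Pi$ in two cases.
\begin{itemize}
\item \emph{Case I: $\eps\le10^{-4}$.} Let $\theta=1-200\eps$. Let $\Pi$ project onto the span of the eigenvectors of $\hW$ with eigenvalues at least $\theta$.
\item \emph{Case II: $\eps>10^{-4}$.} Let $\theta=\gamma^3/8$. Let $\Pi$ project onto the span of the eigenvectors of $\hW$ with eigenvalues at least $\theta$ in absolute value.
\end{itemize}
In Case I, $\theta\ge\exp(-400\eps)\ge\gamma^{400}$. In Case II, $\gamma^{30000}\le\exp(-3)<1/8$, and so $\theta\ge\gamma^{30003}$. Thus, in both cases $\theta^2\ge\gamma^{C_0}$ and $q\ge64\,\theta^{-2t-2}Z^*$.

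Let $\chi_x$ be the indicator of the vertex $x$ divided by $\sqrt{w_x}$. Similarly, let $\chi_{x,i}$ be the indicator of the pair $(x,i)$ divided by $\sqrt{w_x}$. These functions form orthonormal bases of the two spaces. Let $p_x=w_x\psi(x)^2$; this is a probability distribution on $S$. Given a sequence $(x_1,i_1),\dots,(x_q,i_q)$ in $S\times[k]$, the algorithm computes
\begin{equation}\label{eq:X}
X=\frac1q\sum_{j=1}^q\frac{\Pi\chi_{x_j,i_j}}{\sqrt{p_{x_j}}}.
\end{equation}

\begin{claim}\label{cl:sample}
For some sequence, $\|X-\Pi F^*\|\le\theta/8$.
\end{claim}
\begin{proof}
Every constraint is a permutation. Therefore, if we sum $\hW F$ over the labels of each vertex, we get $W$ applied to the label sums of $F$. In particular, the label sums of the nonnegative function $\hW^t\chi_{x,i}$ are given by $W^t\chi_x$. A sum of squares of nonnegative numbers is at most the square of their sum. Hence,
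$$\|\Pi\chi_{x,i}\|\le\theta^{-t}\|\hW^t\chi_{x,i}\|\le\theta^{-t}\|W^t\chi_x\|.$$
Draw $x$ from the distribution $p$, and let $Y=\Pi\chi_{x,\sigma(x)}/\sqrt{p_x}$. Since $F^*=\sum_x\sqrt{p_x}\,\chi_{x,\sigma(x)}$, we have $\E[Y]=\Pi F^*$. Also,
$$\E\|Y\|^2=\sum_{x\in S}\|\Pi\chi_{x,\sigma(x)}\|^2\le\theta^{-2t}\tr W^{2t}\le\theta^{-2t}Z^*.$$
The average $X$ of $q$ independent copies of $Y$ has the form \eqref{eq:X}, and $\E\|X-\Pi F^*\|^2\le\theta^{-2t}Z^*/q\le\theta^2/64$.
\end{proof}

From now on, $X$ is the vector from Claim~\ref{cl:sample}.

\medskip\noindent\textbf{Step 3, Case I: Choosing Labels by a Margin.}
By \eqref{eq:Fstar},
$$200\eps\,\|F^*-\Pi F^*\|^2\le\langle F^*,(I-\hW)F^*\rangle\le3\eps.$$
Hence, $\|F^*-\Pi F^*\|\le1/8$ and $\|X-F^*\|\le1/4$. Since $X$ lies in the range of $\Pi$,
\begin{equation}\label{eq:X-energy}
\langle X,(I-\hW)X\rangle\le200\eps\|X\|^2\le200\eps\cdot\frac{25}{16}.
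\end{equation}
At every vertex, we keep the best label and give it a weight equal to its lead over the others. That is, we let $H(u)=\Gamma(X(u))$, where $\Gamma:\bbR^k\to\bbR^k$ is defined by
$$\Gamma(z)_i=\Big(z_i-\max_{j\ne i}\,(z_j)_+\Big)_+,\qquad y_+=\max\{y,0\}.$$
The vector $\Gamma(z)$ has at most one nonzero coordinate, so $H\in\calC$. The map $\Gamma$ commutes with permutations of the coordinates and with multiplication by positive numbers. It is also $2$-Lipschitz. Indeed, $\Gamma(z)$ and $\Gamma(z')$ differ in at most two coordinates, and
$$|\Gamma(z)_i-\Gamma(z')_i|\le|z_i-z_i'|+\max_{j\ne i}|z_j-z'_j|\le\sqrt2\,|z-z'|.$$
Since $\Gamma(F^*(u))=F^*(u)$, we get $\|H-F^*\|\le1/2$, and thus $\|H\|\ge1/2$.

The equation $W\psi=\psi$ says that $\frac12\sum_{e\ni u}\mu_e=w_u\psi(u)^2$ for all $u\in S$. Expanding the squares and using \eqref{eq:lift}, we see that for every $F$,
$$\langle F,(I-\hW)F\rangle=\frac12\sum_{e=(u,v):\,\mu_e>0}\mu_e\sum_{i=1}^k\Big(\frac{F(u,i)}{\psi(u)}-\frac{F(v,\pi_e(i))}{\psi(v)}\Big)^2.$$
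By the properties of $\Gamma$, the inner sum for $F=H$ is at most $4$ times the inner sum for $F=X$. So by \eqref{eq:X-energy},
$$\langle H,(I-\hW)H\rangle\le1250\eps\le5000\eps\|H\|^2.$$
As $5000\eps\le1/2$, we have $1-5000\eps\ge\exp(-10^4\eps)\ge\gamma^{C_0}$. This proves \eqref{eq:goal}.

\medskip\noindent\textbf{Step 3, Case II: Best Responses.}
In this case,
$$\|\hW X-\hW F^*\|\le\|X-\Pi F^*\|+\|\hW(I-\Pi)F^*\|\le2\theta=\gamma^3/4.$$
A \emph{best response} to a function $F$ is a function $H\in\calC$ with $\|H\|\le1$ that maximizes $\langle H,F\rangle$. To compute it, keep one largest coordinate of each $F(u)$ if it is positive, set all other coordinates to zero, and normalize the result if it is nonzero. Let $H_1$ be a best response to $\hW X$, and $H_2$ a best response to $\hW H_1$. The function $F^*$ is feasible in both maximizations. Therefore,
$$\langle H_2,\hW H_1\rangle\ge\langle H_1,\hW F^*\rangle\ge\langle H_1,\hW X\rangle-\frac{\gamma^3}{4}\ge\langle F^*,\hW X\rangle-\frac{\gamma^3}{4}\ge\langle F^*,\hW F^*\rangle-\frac{\gamma^3}{2}\ge\frac{\gamma^3}{2}.$$
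For every $u$, let $H(u)$ be $H_1(u)$ or $H_2(u)$ according to a fair coin, where the coins are pairwise independent. Then $H\in\calC$ and $\E\|H\|^2\le1$. Let $\bar H=(H_1+H_2)/2$. We have
$$\E\langle H,\hW H\rangle\ge\langle\bar H,\hW\bar H\rangle\ge\frac12\langle H_2,\hW H_1\rangle\ge\frac{\gamma^3}{4}.$$
The first inequality holds term by term in \eqref{eq:lift}. It is an equality for edges that are not loops. For loops, which carry the identity permutation, it follows from Jensen's inequality. The second inequality holds because $H_1$, $H_2$, and $\hW$ are nonnegative. So some outcome $H\neq0$ has $\langle H,\hW H\rangle\ge\frac{\gamma^3}{4}\|H\|^2\ge\gamma^{C_0}\|H\|^2$. The algorithm tries all the points of a pairwise independent sample space of size $O(n)$. This proves \eqref{eq:goal} and finishes the proof of Theorem~\ref{thm:soft}.
\end{proof}

\section{From Soft Labelings to Labelings}\label{sec:complete}
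A soft labeling may be supported on a small part of the graph. To label the rest, we round it, remove the labeled set, and repeat.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with three simplifications. If $\OPT=0$, we solve the game by propagating labels in every connected component. Otherwise, we may assume that $\OPT$ is known, since we can try all values in $[m]$ and keep the best $\eta$-buffered labeling found. Next, we may assume that $\beta\ge1/\log_2n$, because raising $\beta$ to this value improves the guarantee and respects the time bound. In particular, $K=O(n)$. Finally, we replace each $w_u$ with $(w_u+1/n)/2$. Now $w_u\ge1/(2n)$, and it suffices to find a buffer of weight at most $\eta/2$. Let $\eta'=\eta/10$ and $\zeta=1/(2nm)$.

Let $R_1=V$. In iteration $j$, we have a set $R_j$ of remaining vertices, of weight $r_j=w(R_j)$. If $\sqrt{r_j}\le\eta'$, we add $R_j$ to the buffer and stop. Otherwise, we define a game on $R_j$. Vertex $u$ gets weight $w_u/r_j$, and every constraint inside $R_j$ gets cost $\zeta$. At this point, $\deg_c(u)\le1/(4n)$ for all $u$. We add a loop at each $u$ so that $\deg_c(u)$ becomes exactly $w_u/r_j$. The resulting game is $2n$-normalized and has total cost $1$. Its value is at least $\gamma=1-\zeta\,\OPT$.

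By Theorem~\ref{thm:soft}, we find a soft labeling $(f_j,\sigma_j)$ of value at least $\gamma^{3K}\ge1-3K\zeta\,\OPT$. Since $\gamma\ge1-1/(2n)$ and $K=O(n)$, we have $\gamma^{-8K}=O(1)$. Also, $1/(1-\gamma)\le2nm$. So this takes time $(nk)^{O(n^\beta/\beta^2)}\poly(m)$.

We apply Lemma~\ref{lem:buffer} with $\xi=3K\zeta\,\OPT$ and buffer parameter $\eta'/\sqrt{r_j}$. We get disjoint sets $P_j\neq\varnothing$ and $B_j$ in $R_j$. Let $m_j$ be the number of constraints inside $R_j$ that are bad for $(P_j,B_j,\sigma_j)$. Then
$$w(B_j)\le2\eta'\,\frac{w(P_j)}{\sqrt{r_j}}\qquad\text{and}\qquad m_j\le\frac1\zeta\cdot\frac{8\xi\sqrt{r_j}}{\eta'}\cdot\frac{w(P_j)}{r_j}=\frac{24K\,\OPT}{\eta'}\cdot\frac{w(P_j)}{\sqrt{r_j}}.$$
We label $P_j$ according to $\sigma_j$, add $B_j$ to the buffer, and let $R_{j+1}=R_j\setminus(P_j\cup B_j)$.

There are at most $n$ such iterations, and
$$\sum_j\frac{w(P_j)}{\sqrt{r_j}}\le\sum_j\frac{r_j-r_{j+1}}{\sqrt{r_j}}\le\int_0^1\frac{dr}{\sqrt r}=2.$$
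Thus, the buffer has weight at most $4\eta'+\eta'^2\le\eta/2$. Consider a violated constraint with endpoints in $P_i$ and $P_j$, where $i\le j$. It lies inside $R_i$ and is bad in iteration $i$. Hence, the cost of the buffered labeling is at most $\sum_jm_j\le480K\,\OPT/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We again maintain the set $R$ of unlabeled vertices. Let $m'$ be the number of constraints inside $R$. We repeat the following step while $m'\ge(1-\gamma/2)m$.

The optimal labeling violates at most $(1-\gamma)m$ constraints. So the fraction of the constraints inside $R$ that it satisfies is at least
$$1-\frac{1-\gamma}{1-\gamma/2}=\frac{\gamma}{2-\gamma}\ge\gamma^2.$$
Give every constraint inside $R$ cost $\gamma/m'$, and let $w_u=\deg_c(u)+(1-\gamma)/|R|$ for $u\in R$. This game is $N$-normalized for $N=n/(1-\gamma)$, and its value is at least $\gamma^3$. Theorem~\ref{thm:soft} gives a soft labeling of value at least $\gamma^{9K}$ in time $(nk)^{O_{\gamma,\beta}(n^\beta)}\poly(m)$. By Lemma~\ref{lem:small-round}, we get a nonempty labeled set $P\subseteq R$. We fix its labels and remove it from $R$. Of the constraints that leave $R$ in this step, at least a $\gamma^{18K}/4$ fraction lie inside $P$ and are satisfied.

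We stop after at most $n$ steps and label the remaining vertices arbitrarily. By then, more than $\gamma m/2$ constraints have left $R$. Hence, the labeling has value at least $\gamma^{18K+1}/8$.
\end{proof}

\section{Spectral Cells -- Proofs}\label{sec:cells-proofs}
In this section, we prove Theorems~\ref{thm:one-cell} and~\ref{thm:list}. Fix costs $0\le c'\le c$. For a nonempty $S\subseteq V$, let $c'[S]$ be the costs that agree with $c'$ on the edges inside $S$ and vanish on all other edges. Let
$$\lambda(S)=\|A_{c'[S]}\|=\max\Big\{\frac{\langle f,A_{c'}f\rangle}{\|f\|^2}:f\ne0\text{ is supported on }S\Big\}.$$
When $\lambda(S)>0$, we consider the operator $W=A_{c'[S]}/\lambda(S)$ on functions on $S$, and let $Z_j=\tr W^{2j}$. The eigenvalues of $W$ lie in $[-1,1]$, and one of them equals $1$. Therefore,
$$N\ge|S|=Z_0\ge Z_1\ge Z_2\ge\dots\ge1.$$
We first show that if this sequence decreases slowly, then we can shrink $S$ by a large factor at a small price. There is no square root loss: the quantity $1-\lambda(S)Z_{j+1}/Z_j$ is only multiplied by a factor close to $1$.

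\begin{lemma}\label{lem:shrink}
Suppose that $\lambda(S)>0$ and $Z_j>64$. Then in time $\poly(|V|,|E|,j)$, we can find a nonempty $T\subset S$ such that
$$w(T)\le\frac{w(S)}{\sqrt{Z_j}}\qquad\text{and}\qquad1-\lambda(T)\le\frac{1-\lambda(S)\,Z_{j+1}/Z_j}{1-8/\sqrt{Z_j}}.$$
\end{lemma}
\begin{proof}
Recall that $\chi_x$ is the indicator of $x$ divided by $\sqrt{w_x}$. For $x\in S$, let $h_x=W^j(I+W)\chi_x$, extended by zero outside of $S$. These functions are nonnegative. Let
$$D=\sum_{x\in S}\|h_x\|^2=\tr W^{2j}(I+W)^2,\qquad D'=\sum_{x\in S}\langle h_x,Wh_x\rangle=\tr W^{2j+1}(I+W)^2.$$
Every power of $W$ has nonnegative entries, and thus a nonnegative trace. Hence, $D\ge Z_j$ and $D'\ge2Z_{j+1}$. Further,
$$D-D'=\tr W^{2j}(I-W^2)(I+W)\le2(Z_j-Z_{j+1}).$$
It follows that
\begin{equation}\label{eq:ratio}
\frac{D}{D'}\le1+\frac{Z_j-Z_{j+1}}{Z_{j+1}}=\frac{Z_j}{Z_{j+1}}.
\end{equation}

The operator $W$ need not be stochastic, so an individual $h_x$ may have a large $\ell_1$ norm. However, we can bound these norms on average. Since $W$ is self-adjoint and the functions $\chi_x$ form an orthonormal basis,
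\begin{equation}\label{eq:l1}
\sum_{x\in S}\|h_x\|_1^2=\sum_{x\in S}\langle\ONE_S,h_x\rangle^2=\|W^j(I+W)\ONE_S\|^2\le4w(S).
\end{equation}

Let $\tau_x=\sqrt{Z_j}\,\|h_x\|_1/w(S)$ and $g_x=(h_x-\tau_x)_+$. By Markov's inequality, the support of $g_x$ has weight at most $w(S)/\sqrt{Z_j}$. Pointwise, $g_x^2\ge h_x^2-2\tau_xh_x$. So by \eqref{eq:l1} and since $D\ge Z_j$,
\begin{equation}\label{eq:mass}
\sum_{x\in S}\|g_x\|^2\ge D-2\sum_{x\in S}\tau_x\|h_x\|_1\ge D-8\sqrt{Z_j}\ge\big(1-8/\sqrt{Z_j}\big)D.
\end{equation}
Let $\calE(f)=\|f\|^2-\langle f,A_{c'}f\rangle$. The map $y\mapsto(y-\tau_x)_+$ is $1$-Lipschitz and fixes $0$. Thus, $\calE(g_x)\le\calE(h_x)$ by \eqref{eq:energy}. Using \eqref{eq:ratio}, we get
\begin{equation}\label{eq:en}
\sum_{x\in S}\calE(g_x)\le D-\lambda(S)D'\le\big(1-\lambda(S)Z_{j+1}/Z_j\big)D.
\end{equation}
Among the nonzero functions $g_x$, choose the one with the smallest ratio $\calE(g_x)/\|g_x\|^2$, and let $T$ be its support. Then $1-\lambda(T)$ is at most this ratio. The lemma follows from \eqref{eq:mass} and \eqref{eq:en}.
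\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one-cell}]
Let $\alpha=\ln(1/s)/\ln N$, so that $N^{-\alpha}=s$. We say that a nonempty set $S$ is \emph{admissible} if
$$\lambda(S)\ge s\cdot w(S)^\alpha.$$
The set $V$ is admissible. Every admissible set has $\lambda(S)\ge s^2$, because $w(S)\ge1/N$. We show that if $S$ is admissible and $Z_t>Z^*$, then we can find an admissible proper subset of $S$.

First, there is an index $j<t$ with $Z_{j+1}\ge Z_j^{1-\alpha/4}$. Otherwise, we would have $\ln Z_{j+1}\le\exp(-\alpha/4)\ln Z_j$ for all $j<t$. By the choice of $t$, this would give
$$\ln Z_t\le\exp(-\alpha t/4)\ln N\le\frac\beta2\ln N,$$
which contradicts $Z_t>Z^*$. Fix such an index $j$, and let
$$Z=Z_j,\qquad\rho=\lambda(S)\frac{Z_{j+1}}{Z_j},\qquad\kappa=\frac{8}{\sqrt Z}.$$
Since $Z^*<Z\le N$, we have
$$\rho\ge\lambda(S)Z^{-\alpha/4}\ge s^3,\qquad\kappa\le\frac{\beta s^3}{48}\le\frac{\beta\rho}{48},\qquad Z^{-\alpha/4}\le N^{-\alpha\beta/8}=s^{\beta/8}.$$
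Let $T$ be the set from Lemma~\ref{lem:shrink}. Using $1-\rho\le1-s^3\le3(1-s)$ and $\kappa\le1/2$, we get
$$\lambda(T)\ge\rho-\frac{\kappa}{1-\kappa}(1-\rho)\ge\rho-6\kappa(1-s)\ge\rho\Big(1-\frac\beta8(1-s)\Big)\ge\rho\,s^{\beta/8}.$$
The last step is Bernoulli's inequality. Therefore,
$$\lambda(T)\ge\lambda(S)Z^{-\alpha/2}\ge s\Big(\frac{w(S)}{\sqrt Z}\Big)^\alpha\ge s\cdot w(T)^\alpha.$$
So $T$ is admissible.

Starting with $V$ and shrinking the set at most $|V|$ times, we reach an admissible $S$ with $Z_t\le Z^*$. Let $\psi$ be a nonnegative unit eigenvector of $A_{c'[S]}$ with eigenvalue $\lambda(S)$, and let $S'\subseteq S$ be its support. The eigenvalue equation at the vertices of $S\setminus S'$ shows that no edge with $c'_e>0$ joins $S'$ to $S\setminus S'$. Hence, $W$ is block diagonal. Passing from $S$ to $S'$ preserves the top eigenvalue and does not increase $Z_t$. We conclude that $(S',c'[S'],\psi)$ is an $(s,\beta)$-cell.
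\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
We maintain a fractional guess for the indicator vector of $E^*$. The guess lies in the polytope
$$\calP=\Big\{a\in[0,1]^E:\sum_ec_ea_e\ge\gamma\Big\}.$$
Given $a\in\calP$, let $c'_e=c_ea_e^K$. Since $c(E)\le1$ and $K\ge1$, Jensen's inequality gives
$$\|A_{c'}\|\ge\langle\ONE,A_{c'}\ONE\rangle=\sum_ec_ea_e^K\ge\Big(\sum_ec_ea_e\Big)^K\ge s.$$
So by Theorem~\ref{thm:one-cell}, we can find an $(s,\beta)$-cell $(S,b,\psi)$ with $b\le c'$. Let $\lambda$ be its strength and $\mu$ its edge distribution. If $\mu_e>0$, then $a_e>0$. By the convexity of $y\mapsto y^{-K}$,
$$\Big(\sum_e\mu_ea_e\Big)^{-K}\le\sum_{e:\,\mu_e>0}\mu_ea_e^{-K}\le\frac{\langle\psi,A_c\psi\rangle}{\lambda}\le\frac{1}{s^2}=\gamma^{-2K}.$$
That is,
\begin{equation}\label{eq:guess}
\sum_e\mu_ea_e\ge\gamma^2.
\end{equation}

Let $\Delta=\gamma^2-\gamma^3$. We start with the all-ones vector $a$, which lies in $\calP$. In every round, we compute the cell for the current $a$ and add it to the list. Then we replace $a$ with the Euclidean projection $a'$ of $a-\Delta\mu$ onto $\calP$. We perform $\lfloor|E|/\Delta^2\rfloor+1$ rounds. Note that this procedure does not depend on $E^*$.

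Let $a^*\in\calP$ be the indicator vector of $E^*$. Consider a round in which $\mu(E^*)<\gamma^3$. By \eqref{eq:guess}, $\sum_e\mu_e(a_e-a^*_e)\ge\Delta$. The projection does not increase the distance to $a^*$, and $\mu$ has Euclidean length at most $1$. Hence,
$$|a'-a^*|^2\le|a-a^*|^2-2\Delta\sum_e\mu_e(a_e-a_e^*)+\Delta^2\le|a-a^*|^2-\Delta^2.$$
Initially, $|a-a^*|^2\le|E|$. So the inequality $\mu(E^*)<\gamma^3$ cannot hold in all rounds.
\end{proof}

\end{document}
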